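\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\ee}{\mathbf e}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Tt}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\gd}{\operatorname{gd}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Annuloids as Singularity Models]{Annuloids as Singularity Models for Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

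\begin{abstract}
We prove that translating annuli of Hoffman, Mart\'in, and White occur as singularity models. For each $b>\pi/2$, every annuloid in their family with inner width $b$ and small enough necksize is a blowup of a mean curvature flow of immersed spheres in $\RR^3$. The flow has one singular point, its curvature grows like $(T-t)^{-2/3}$, and its tangent flow is a plane of multiplicity four. More generally, a translator of any finite genus, stable or not, is a blowup provided that it has finitely many ends, each shaped like the end of a $\Delta$-wing, and has no square-integrable Jacobi field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface $M$ in $\RR^3$ is a {\bf translator} if the surfaces $M-t\ee_3$ move by mean curvature. We call $M$ a {\bf blowup} if this motion is a smooth limit of parabolic dilations of a single mean curvature flow of closed immersed surfaces, taken at times that approach its first singular time. Much of the interest in translators comes from the possibility that they are blowups.

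The complete translating graphs are the bowl soliton, the grim reaper surfaces, and the $\Delta$-wings \cite{HIMW}. The bowl soliton is a blowup \cite{AV2}, and so is the untilted grim reaper surface \cite{Ang}. For embedded flows, the work of Bamler and Kleiner \cite{BK} leaves the bowl as the only nonflat possibility. For immersed flows, Hoffman, Mart\'in, and White \cite{HMW1} asked which translators are blowups. They noted that a blowup has finite topology and finite entropy, and they recorded those two surfaces as the only known cases.

In \cite{HMW2}, the same authors found a large supply of new candidates. An {\bf annuloid} is, roughly, a properly embedded translating annulus that lies in a slab, is symmetric in the planes $\{x=0\}$ and $\{y=0\}$, encircles the $z$-axis, and is asymptotic as $z\to-\infty$ to four planes $\{y=\pm b\}$ and $\{y=\pm B\}$, with $b\le B$. Its {\bf necksize} $x(M)$ is the distance from the $z$-axis to $M\cap\{y=0\}$. For each $b\ge\pi/2$ they construct a family $\Aa(b)$ that contains annuloids of every necksize. They ask whether any of their examples is a blowup, and they describe the question as very challenging.

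In this paper, we show that the answer is yes.

\begin{theorem}\label{annuloid-theorem}
For each $b>\pi/2$, there is an $\eps(b)>0$ such that every $M\in\Aa(b)$ with $x(M)<\eps(b)$ is a blowup of a mean curvature flow of immersed spheres in $\RR^3$.
\end{theorem}

To our knowledge, these are the first nonflat translators in $\RR^3$ that are known to be blowups and are not simply connected.

Theorem~\ref{annuloid-theorem} is a case of a general criterion. A {\bf $\Delta$-end} is an annular end that looks like two grim reaper surfaces over a common strip, tilted downward in opposite directions; see Definition~\ref{end-definition}. The {\bf Jacobi operator} of a translator with unit normal $\nu=(\nu_1,\nu_2,\nu_3)$ is
\[
 L=\Delta-\nabla z\cdot\nabla+|A|^2 .
\]
It annihilates each $\nu_i$, and it is symmetric on $L^2(M,e^{-z})$. Let $\Gg$ be a group of symmetries of $(M,\nu)$ contained in the group generated by the reflections in $\{x=0\}$ and $\{y=0\}$. (The group may be trivial.) We say that $M$ is {\bf $\Gg$-nondegenerate} if $Lv=0$ has no nonzero $\Gg$-invariant solution in $L^2(M,e^{-z})$.

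\begin{theorem}\label{main-theorem}
Let $M$ be a connected, oriented, immersed translator without boundary that is the union of a compact set and $k\ge1$ $\Delta$-ends. Suppose that $M$ is $\Gg$-nondegenerate. Let $\overline M$ be the closed surface obtained by adding a point to each end, and put $z_*=z_*(t)=(3|t|)^{1/3}$. Then there is a smooth mean curvature flow $t\in[-T,0)\mapsto N_t$ of immersions of $\overline M$ with the following properties.
\begin{enumerate}
\item Away from the origin, the flow extends smoothly to $t=0$.
\item As $t\to0$, the flows
\[
 \theta\mapsto z_*^{-2}\big(N_{t+z_*^4\theta}-z_*\ee_3\big)
\]
converge smoothly, with multiplicity one, to $\theta\mapsto M-\theta\ee_3$.
\item $\max_{N_t}|A|$ lies between two positive multiples of $|t|^{-2/3}$.
\item The tangent flow at the origin is the plane $\{y=0\}$ with multiplicity $2k$.
\end{enumerate}
\end{theorem}

There is no assumption on the genus or on the Morse index of $M$, and different ends may have different widths.

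We show that every capped annuloid has two $\Delta$-ends (Corollary~\ref{capped-corollary}). Thus every nondegenerate capped annuloid is a blowup. We then show that annuloids with small necks are nondegenerate (Theorem~\ref{neck-theorem}). We do not know whether capped annuloids with large necks are nondegenerate. The uncapped annuloids and the prongs of \cite{HMW2} have wings that do not tilt downward, and our theorem does not apply to them.

\subsection*{How the singularity forms}

Write $\zeta=z+ix$. Near the origin, $N_t$ has $2k$ {\bf sheets}. The sheet that corresponds to an asymptotic plane $\{y=b\}$ of $M$ is close to the graph $y=b(|\zeta|^2+4t)$. The sheets pass through one another near the circle $|\zeta|=2|t|^{1/2}$, and at time $0$ they are all tangent at the origin.

Much farther out, the sheets are joined in pairs along folds, which we call {\bf edges}. An edge between sheets at distance $\pi w$ looks like a grim reaper surface, and it retreats with speed $1/w$. Since $w$ is a multiple of $|\zeta|^2$, this law of motion has constant speed in the coordinate $\zeta^3$. Hence there are edges that are straight lines in that coordinate. We arrange for all the edges to meet at the {\bf vertex} $\zeta=z_*(t)$, at the angles prescribed by the ends of $M$, and there we insert a copy of $M$ scaled by $z_*^2$. The vertex reaches the origin at the moment when the sheets become tangent.

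This picture is unstable in several ways, so the main task is to find an exact solution that follows it all the way to time $0$. We do that by inverting the linearized flow in a space of functions that vanish to high order at the singular point.

\subsection*{Related work}

The closest antecedent is the analysis of cusps in curve shortening by Angenent and Vel\'azquez \cite{AV1}, in which a grim reaper runs into the crossing point of two nearly parallel arcs. Constructing singularities by matched expansions and a choice of finitely many unstable modes goes back, for mean curvature flow, to \cite{Vel,AV2}. Our division into coupled model problems is in the spirit of the inner--outer gluing method \cite{DPW}. The speed law for edges appears in the ancient solutions of \cite{AY,BLT}. The asymptotic structure of general translators in slabs is described in \cite{GMM}. Other recent work constructs closed flows with prescribed tangent flows \cite{CLSZ}, constructs Lagrangian flows with minimal blowups \cite{SS}, and analyzes minimal bubbles at singularities of immersed surfaces \cite{BN}.

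Apart from the properties of annuloids in Theorem~\ref{quoted-theorem}, we use only standard facts, chiefly the maximum principle and the interior $L^q$ and Schauder estimates \cite{Lie}. We write $f\lesssim g$ if $f\le Cg$, where $C$ depends only on $M$ and on choices fixed earlier.

\section{$\Delta$-Ends}\label{ends-section}

In this section, we show that a $\Delta$-end approaches its two grim reaper surfaces exponentially fast, and that the ends of capped annuloids are $\Delta$-ends.

Let $b^-<b^+$, and suppose that $\sigma:=(b^+-b^-)/\pi>1$. Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/\sigma$. For $o\in\RR$, let $\Gamma^\pm(o)$ be the tilted grim reaper surface
\[
 z\cos\alpha\pm x\sin\alpha=o+\sigma\log\cos\frac{y-(b^++b^-)/2}{\sigma},
 \qquad b^-<y<b^+.
\]

\begin{definition}\label{end-definition}
A {\bf $\Delta$-end} is a properly embedded translator $E\cong S^1\times[0,\infty)$, contained in a slab $\{|y|\le C\}$, for which there are numbers $b^\pm$ as above and a smooth function $\phi(x)$ with the following properties.
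\begin{enumerate}
\item As $x\to\pm\infty$, we have $\phi'\to\mp\tan\alpha$ and $\phi''\to0$, and $E-(x,0,\phi(x))$ converges smoothly, with multiplicity one, to $\Gamma^\pm(0)$.
\item The {\bf depth} $D=\phi(x)-z$ is bounded below on $E$. For large $D_0$, the set $E\cap\{D\ge D_0\}$ consists of two graphs $y=Y^\pm(x,z)$ over $\{D\ge D_0\}$. As $D\to\infty$, the functions $Y^\pm-b^\pm$ and their derivatives tend uniformly to $0$.
\end{enumerate}
\end{definition}

After changing $\phi$ on a bounded interval, we may assume that $|\phi''|\le1/2$.

\begin{lemma}[Barrier Lemma]\label{barrier-lemma}
Let $E$ be a $\Delta$-end and let $0<\delta<1$. There are a function $W$ comparable to $e^{\delta z}$ and a constant $c>0$ such that $LW\le-cW$ outside a compact subset of $E$.
\end{lemma}

\begin{proof}
Put $h=e^{-D/\sigma^2}$ and $W=e^{\delta z}(1+Ch^{1-\delta})$. Since $\Delta z=-\nu_3^2$, we have
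\begin{equation}\label{exp-formula}
 Le^{\delta z}=(\delta^2|\nabla z|^2-\delta+|A|^2)e^{\delta z}.
\end{equation}
We examine $LW/W$ along a divergent sequence. If $D\to\infty$, then $LW/W\to\delta^2-\delta$. If $D$ stays bounded, we may compute on $\Gamma^\pm(0)$ with $\phi$ linear. There $h=\sigma|\nu_3|$ and $|A|^2=\nu_3^2$, so both $h$ and $e^z$ are positive Jacobi fields. Consequently,
\[
 L(e^{\delta z}h^{1-\delta})=-\delta(1-\delta)\,|\nabla(z-\log h)|^2\,e^{\delta z}h^{1-\delta}.
\]
Differentiating along a ruling shows that $|\nabla(z-\log h)|\ge\sin\alpha$. Also $|A|^2\le h^{1-\delta}$. Together with \eqref{exp-formula}, this gives a negative upper bound for $LW/W$ if $C=2/(\delta(1-\delta)\sin^2\alpha)$.
\end{proof}

\begin{theorem}\label{exponential-theorem}
If $E$ is a $\Delta$-end, there are $o^+,o^-\in\RR$ and $\mu>0$ with the following property. Outside a compact set, $E\cap\{\pm x\ge-2\}$ is a normal graph over part of $\Gamma^\pm(o^\pm)$, and the graphing function and all its derivatives are $O(e^{\mu z})$.
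\end{theorem}

\begin{proof}
Let $\mathcal D=\Delta-\nabla z\cdot\nabla$. If $f$ is a function on $\RR^3$, then $\mathcal Df$ is the trace over $TE$ of the Hessian of $f$, minus $\partial_zf$. Thus $\mathcal Dy=0$ and, for a small $c>0$,
\[
 \mathcal De^{-cD}\le\big(c^2(1+\phi'^2)+c|\phi''|-c\big)e^{-cD}\le-\tfrac c4e^{-cD}.
\]
On the graph of $Y^+$, let $f=\pm(y-b^+)-Ce^{-cD}$, where $C$ is so large that $f\le0$ on $\{D=D_0\}$. Suppose that $\sup f>0$. For small $\eta>0$, the function $f-\eta\sqrt{1+x^2}$ has an interior maximum, at a depth bounded independently of $\eta$. At that point its image under $\mathcal D$ is at least $(cC/4)e^{-cD}-\eta>0$, which is impossible. The same argument applies to $Y^-$. By elliptic estimates,
\begin{equation}\label{sheet-decay}
 Y^\pm-b^\pm=O(e^{-cD}),\quad\text{with all derivatives.}
\end{equation}
In particular, after increasing $D_0$, the function $1+e^{-cD}$ is a supersolution of $L$ on $\{D\ge D_0\}$.

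We treat the right half of $E$; the left half is the same. Let $\ee=(\cos\alpha,0,-\sin\alpha)$ be the direction of the rulings of $\Gamma^+$, and let $u=\nu\cdot\ee$. Let $W$ be given by Lemma~\ref{barrier-lemma} with $\delta=c$. Put $E'=E\cap\{x\ge x_0\}$ and $E''=E'\cap\{D\le D_0\}$. We choose $x_0$ large, and $\nu$ suitably, so that $LW<0$ on $E'$, and so that on $E''$ the function $\nu_3$ is at least $|u|$ and is bounded below by a positive constant. At infinity in $E'$, we have $u\to0$ and $\liminf\nu_3\ge0$.

\begin{claim*} $|u|\lesssim e^{cz}$ on $E'$.
\end{claim*}

By \eqref{sheet-decay}, there is a $C$ such that $|u|+|\nu_3|<CW$ on $\{x=x_0\}$. Let $\lambda\in[0,1]$ be the least nonnegative number such that
\[
 f:=u-CW-\lambda\nu_3\le0\quad\text{on }E''.
\]
Then $Lf>0$ on $E'$, $f<0$ on $\{x=x_0\}$, and $\limsup f\le0$ at infinity. Comparison with multiples of $1+e^{-cD}$ shows that $f\le0$ on $E'\setminus E''$ as well. If $\lambda>0$, then $f$ vanishes at some point of $E''$, because $u/\nu_3\to0$ at infinity in $E''$. That point is an interior maximum of $f$, contrary to $Lf>0$. Hence $\lambda=0$ and $u\le CW$. The same holds for $-u$, and the claim is proved.

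The curve $E''\cap\{\nu_2=0\}$ has slope $dz/dx=-\nu_1/\nu_3=-\tan\alpha+O(|u|)$, and its height is $\phi(x)+o(1)$. By the claim, $\phi(x)+x\tan\alpha$ converges. Therefore $E-\lambda\ee$ converges, as $\lambda\to\infty$, to a surface $\Gamma^+(o^+)$.

Now follow the integral curve of the tangent field $\ee-u\nu$ from a point $P\in E'$. Along it, $z$ decreases at a definite rate. By the claim, its projection to $\ee^\perp$ has length $O(e^{cz(P)})$, so the curve is asymptotic to a line, which must lie in $\Gamma^+(o^+)$. Hence $P$ is within $O(e^{cz(P)})$ of $\Gamma^+(o^+)$. For $|x|\le x_0$, a bound of the same form follows from \eqref{sheet-decay}. Definition~\ref{end-definition} shows that the surface is a normal graph, and elliptic estimates give the bounds on derivatives.
\end{proof}

Here are the facts about annuloids that we need. The numbers refer to the revised (July 2024) version of \cite{HMW2}. We take $b^\pm=\pm b$.

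\begin{theorem}[Hoffman--Mart\'in--White]\label{quoted-theorem}
Let $b>\pi/2$ and let $M\in\Aa(b)$ have outer width $B$.
\begin{enumerate}
\item $M$ has bounded curvature. As $z\to\infty$, $M-z\ee_3$ converges to the empty set, and $M+z\ee_3$ converges smoothly to the four planes $\{y=\pm b\}$, $\{y=\pm B\}$. {\upshape(Theorems 7.3, 10.6.)}
\item $M\cap\{x\ge x(M)+\pi\}$ has a lower and an upper component, each of the form $\{y=\pm Y(x,z),\ z\le\phi(x)\}$. On the lower one, $Y\to b$ uniformly as $\phi(x)-z\to\infty$. The upper one is also a graph $z=z(x,y)$ over a half-strip with $|y|<B$. {\upshape(Theorems 10.3, 13.4, 14.1.)}
\item If $M$ is {\bf capped}, meaning that the upper function $\phi$ has negative limiting slope, then $B=b$, and the translates of either component by $-(x,0,\phi(x))$ converge smoothly to $\Gamma^+(0)$ as $x\to\infty$. {\upshape(Theorem 14.1.)}
\item If $M_n\in\Aa(b)$ and $x(M_n)\to0$, then $M_n/x(M_n)$ converges smoothly to the catenoid whose waist is the unit circle in $\{z=0\}$. For large $n$, $M_n$ is capped, and $\nu_3$ vanishes only along a closed curve in the ball $\mathbf B(0,2x(M_n))$. {\upshape(Lemma 12.10, Theorems 16.1, 22.5.)}
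\end{enumerate}
\end{theorem}

\begin{corollary}\label{capped-corollary}
If $b>\pi/2$ and $M\in\Aa(b)$ is capped, then both ends of $M$ are $\Delta$-ends.
\end{corollary}

\begin{proof}
By (1) and symmetry, each end consists of one of the components in (2), its mirror image in $\{x=0\}$, and two graphs over a vertical half-strip that join them. Extend the corresponding $\phi$ to an even function on $\RR$. Condition~(1) of Definition~\ref{end-definition} is (3) above.

On the upper component, $Y$ is monotone in $z$ and is less than $b$. By (3), for each $\eps>0$ there is a $D_0$ such that $Y(x,\phi(x)-D_0)>b-\eps$ for all large $x$. Thus $Y\to b$ uniformly as $D\to\infty$ on this component too. (For bounded $x$, use (1).) The curvature bound and elliptic estimates give convergence of the derivatives.
\end{proof}

\section{Small Necks}

In this section, we show that annuloids with small necks are nondegenerate. The idea is that a symmetric Jacobi field would be close to a multiple of $\nu_3$ on the neck, and it would then have flux of the same sign into both ends.

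\begin{lemma}\label{flux-lemma}
Let $\Omega$ be a closed, connected region with compact smooth boundary in a complete translator. Suppose that $\nu_3$ never vanishes on $\Omega$ and that $\nu_3\notin L^2(\Omega,e^{-z})$. Let $v\in L^2(\Omega,e^{-z})$ be a Jacobi field, and put $u=v/\nu_3$. Then $\sup_\Omega|u|\le\max_{\partial\Omega}|u|$. If $u>0$ on $\partial\Omega$, and if $n$ is the conormal that points into $\Omega$, then
\[
 \int_{\partial\Omega}e^{-z}(\nu_3\,\partial_nv-v\,\partial_n\nu_3)<0 .
\]
\end{lemma}

\begin{proof}
Put $m=e^{-z}\nu_3^2$. Then $\operatorname{div}(m\nabla u)=0$ and $\int mu^2<\infty=\int m$. Let $\eta_j$ be compactly supported cutoffs that equal $1$ near $\partial\Omega$, increase to $1$, and satisfy $|\nabla\eta_j|\le1/j$.

Let $c=\max\{0,\max_{\partial\Omega}u\}$. Testing the equation with $(u-c)_+\eta_j^2$ gives
\[
 \int m\eta_j^2|\nabla(u-c)_+|^2\le4j^{-2}\int mu^2\to0 .
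\]
Hence $u\le c$. Likewise $u\ge\min\{0,\min_{\partial\Omega}u\}$. This proves the first assertion. Testing with $u\eta_j^2$ shows that $\int m|\nabla u|^2<\infty$.

Now suppose that $u>c>0$ on $\partial\Omega$, so that $u\ge0$ on $\Omega$. Testing with $\min\{u,c\}\eta_j^2$ and letting $j\to\infty$, we get
\[
 -c\int_{\partial\Omega}m\,\partial_nu=\int_{\{u<c\}}m|\nabla u|^2 .
\]
The right side is positive, since otherwise $u\ge c$ everywhere and $\int mu^2=\infty$. Finally, $m\,\partial_nu=e^{-z}(\nu_3\partial_nv-v\partial_n\nu_3)$.
\end{proof}

\begin{theorem}\label{neck-theorem}
Let $b>\pi/2$, and let $\Gg$ be generated by the reflections in $\{x=0\}$ and $\{y=0\}$. Every $M\in\Aa(b)$ with sufficiently small necksize is $\Gg$-nondegenerate.
\end{theorem}

\begin{proof}
Suppose that $M_n\in\Aa(b)$, that $x(M_n)\to0$, and that $v_n\ne0$ is an invariant Jacobi field in $L^2(M_n,e^{-z})$. For large $n$, the set $C_n=M_n\cap\overline{\mathbf B}(0,3x(M_n))$ is a compact annulus, and the rest of $M_n$ consists of two regions $\Omega_n^\pm$ on which $\nu_3\ne0$. They are $\Delta$-ends by Corollary~\ref{capped-corollary}, so $\nu_3$ is not in $L^2(e^{-z})$ on either of them. Thus Lemma~\ref{flux-lemma} applies. In particular, we may normalize so that $\max_{C_n}|v_n|=1$.

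On $\partial C_n$, $|\nu_3|$ is bounded below independently of $n$. By Lemma~\ref{flux-lemma}, the $v_n$ are uniformly bounded on $M_n$. After dilating by $1/x(M_n)$ and passing to a subsequence, they converge smoothly to a nonzero, bounded, invariant Jacobi field $v$ on the catenoid. The Gauss map turns $v$ into a bounded solution of $\Delta v+2v=0$ on a twice-punctured round sphere, so $v$ is a linear combination of the $\nu_i$. By invariance, $v=c\nu_3$. We may assume that $c>0$.

It follows that $v_n/\nu_3>0$ on both components of $\partial C_n$ for large $n$. Applying Lemma~\ref{flux-lemma} to $\Omega_n^+$ and to $\Omega_n^-$, we find that the vector field $e^{-z}(\nu_3\nabla v_n-v_n\nabla\nu_3)$ has negative flux out of $C_n$. But that vector field has divergence zero.
\end{proof}

Theorem~\ref{annuloid-theorem} now follows from Theorem~\ref{main-theorem}, Theorem~\ref{quoted-theorem}(4), Corollary~\ref{capped-corollary}, and Theorem~\ref{neck-theorem}. In the rest of the paper, $M$ is as in Theorem~\ref{main-theorem}.

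\section{Sheets and Edges}\label{edges-section}

In this section, we construct the pieces of an approximate flow that correspond to one $\Delta$-end. We write
\[
 \zeta=z+ix,\qquad\tau=-t,\qquad\rho=(|\zeta|^4+t^2)^{1/4},\qquad\ell=\rho^2,\qquad R=(\log\rho)^2,
\]
and we work where $\rho$ is small.

For a smooth family of surfaces with normal velocity $V$ and mean curvature vector $H\nu$, the {\bf error} is $\Ee=V-H$. The {\bf linearized operator} is
\[
 P=\partial_t^\perp-\Delta-|A|^2 ,
\]
where $\partial_t^\perp$ is differentiation along normal trajectories. Since $\partial_t^\perp H=\Delta V+|A|^2V$, we have
\begin{equation}\label{PV}
 PV=\partial_t^\perp\Ee .
\end{equation}

We call $\ell\nabla$ and $\ell^2\partial_t^\perp$ the {\bf fast derivatives}. In Sections~\ref{edges-section} and~\ref{approximate-section}, a bound $O(g)$ applies to a quantity and to all its fast derivatives. The symbol $\tO(g)$ allows an extra power of $|\log\rho|$, and $O(\rho^\infty)$ means $O(\rho^j)$ for every $j$. A graph has {\bf size} $O(g)$ if its height divided by $\ell$ is $O(g)$. A differential operator has {\bf size} $O(g)$ if it is $\ell^{-2}$ times a combination of $1$, $\ell\nabla$, $\ell^2\nabla^2$, $\ell^2\partial_t^\perp$ with coefficients $O(g)$.

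\subsection*{The sheets}
For $\beta\in\CC$, the polynomial
\[
 q_\beta=|\zeta|^2+4t+(|\zeta|^2+8t)\Re(\beta\zeta)
\]
solves the heat equation. By the Cauchy--Kovalevskaya theorem, there is a unique analytic solution $y=U^\pm(\zeta,t)$ of graphical mean curvature flow near the origin that has the same Cauchy data as $b^\pm q_\beta$ on $\{x=0\}$. The nonlinear term in that equation is cubic, so comparing Taylor series shows that $U^\pm-b^\pm q_\beta$ vanishes to order $\rho^4$. Put
\[
 m=\tfrac12(U^++U^-),\qquad w=(U^+-U^-)/\pi .
\]

\subsection*{The edges}
On the sector $|3\arg\zeta-\alpha|<\pi$, we use the coordinate
\[
 Z=e^{-i\alpha}\zeta^3/3,\qquad p=\operatorname{Im}Z ,
\]
and we write $\zeta(Z)$ for the inverse. To first approximation, the right edge is the line $\Re Z=\tau/\sigma$, which passes through $\zeta=z_*$. On the punctured half-plane $\mathbf H=\{(p,\tau)\ne0:\tau\ge0\}$, put
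\[
 r=|\zeta(\tau/\sigma+ip)|=(3|\tau/\sigma+ip|)^{1/3},\qquad w_0=\sigma r^2 .
\]
Let $\gd s=\arcsin(\tanh s)$, so that $(\gd s,-\log\cosh s)$ is the grim reaper curve parametrized by arclength. We seek the right edge $S_t$ in the form
\begin{equation}\label{ansatz}
\begin{gathered}
 Z=\Xi+\sigma|\zeta(\Xi+ip)|^4K+ip,\qquad y=m(\zeta,t)+w(\zeta,t)\gd s,\\
 \Xi=\tau/\sigma+\Xi_1+\Xi_2,\qquad K=-\log\cosh s+k_1+k_2,
\end{gathered}
\end{equation}
with parameters $p$ and $s$, where $|s|\le2R$. Here $\Xi_j(p,\tau)$ and $k_j(p,\tau,s)$ are smooth on $\mathbf H$ and $\mathbf H\times\RR$. They are homogeneous in $(p,\tau)$ of degrees $1+j/3$ and $j/3$, and $k_j$ and its derivatives grow at most polynomially in $s$. Note that $\rho/r\to1$ on $S_t$ as $r\to0$. We orient $S_t$ so that $\nu$ points toward increasing $\Re Z$ along $s=0$.

\begin{lemma}[Edge Lemma]\label{edge-lemma}
The functions $\Xi_j$ and $k_j$ can be chosen so that the following hold on $S_t$.
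\begin{enumerate}
\item $\ell\Ee=\tO(\rho^3e^{-|s|})$.
\item For $\pm s\ge1$, $S_t$ is a graph $y=U^\pm+u$, where $u/\ell=O(e^{-|s|})$.
\item In the coordinates $(p,s,t)$, the operator $P$ differs by an operator of size $\tO(\rho)$ from
\[
 P_0v=\partial_tv-r^4v_{pp}-w_0^{-2}(v_s+v\tanh s)_s .
\]
\item $w_0V=-\sech s+\tO(\rho)$, and $V=O(1)$ for $|s|\ge3|\log r|$. Also
\begin{gather*}
 |\nabla p|^2=r^4(1+\tO(\rho)),\qquad \nabla p\cdot\nabla s=\tO(\rho),\\
 \nabla V\cdot\nabla p=\tO(\rho^{-1}),\qquad(\partial_t^\perp-\Delta)p=O(\rho).
\end{gather*}
\item Within distance $O(R)$ of the origin, $z_*^{-2}(S_t-z_*\ee_3)$ is a normal graph over $\Gamma^+(o)$ whose height is $\tO(\rho)$. Here
\[
 o=o_0-\tfrac14\Re(\beta e^{-i\alpha}),
\]
and $o_0$ does not depend on $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute $(\eps\zeta,\eps^2y,\eps^3t)$ for $(\zeta,y,t)$, and restrict the new variables to $1/2\le r\le2$. Then \eqref{ansatz} keeps its form, except that $K$ is multiplied by $\eps$ in the formula for $Z$, that $\Xi_j$ and $k_j$ are multiplied by $\eps^j$, and that $m$ and $w$ become smooth functions of $(\eps,\zeta,t)$. In particular,
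\begin{equation}\label{w-expansion}
 w=\sigma|\zeta|^2(1+\eps\Re(\beta\zeta))+4\eps\sigma t+O(\eps^2).
\end{equation}
If we magnify the original surface by $\eps^{-2}$ about one of its points, the result depends smoothly on $\eps$ up to $\eps=0$, where it is a cylinder over a plane curve. Thus, for arbitrary $\Xi$ and $K$ near the leading terms, the normalized error
\[
 e=\sigma\eps^2|\zeta(\Xi+ip)|^2\,(\cosh s)\,\Ee
\]
is a smooth function of $\eps,p,\tau,s$ and of the derivatives of $\Xi$ and $K$ of order at most $2$. Writing the cylinder as a graph in the direction of $\Re Z$, we find that
\begin{equation}\label{frozen}
\begin{gathered}
 e|_{\eps=0}=N^{-1/2}\Big(-\sigma\Xi_\tau-\frac{(1+\Xi_p^2)(K_{ss}+K_s\tanh s)}{N}\Big),\\
 N=(1+\Xi_p^2)\sech^2s+K_s^2 .
\end{gathered}
\end{equation}
This vanishes when $\Xi=\tau/\sigma$ and $K=-\log\cosh s$.

For functions of the form \eqref{ansatz}, $e$ and its derivatives, including those with respect to $\eps$, grow at most polynomially in $s$. Indeed, for $s\ge1$ we have $K_s\le-1/2$, so we can solve for $s$ in terms of $(\zeta,t)$. The surface is then the graph
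\[
 y=U^+-w\,(\pi/2-\gd s).
\]
Since $U^+$ is an exact solution, every term of the error contains $\pi/2-\gd s$ or one of its derivatives as a factor. Those factors are $O(e^{-s})$, and the other factors grow at most polynomially. The case $s\le-1$ is the same. This also proves (2).

Linearizing \eqref{frozen}, we see that the coefficient of $\eps^j$ in $e$ is
\[
 -\sigma\partial_\tau\Xi_j-(\partial_s^2k_j-\tanh s\,\partial_sk_j)+F_j\qquad(j=1,2).
\]
Here $F_j$ depends only on the terms of lower order. It has polynomial growth in $s$, and by scale invariance it is homogeneous of degree $j/3$ in $(p,\tau)$. The equation $k''-k'\tanh s=F$ has the solution
\[
 k(0)=0,\qquad k'(s)=\cosh s\int_{-\infty}^sF\sech,
\]
which has polynomial growth if $\int_\RR F\sech=0$. So it suffices to solve
\begin{equation}\label{transport}
 \partial_\tau\Xi_j=f(p,\tau):=\frac1{\pi\sigma}\int_\RR F_j\sech s\,ds .
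\end{equation}
Let $f_1(p,\tau)=f(0,\tau)+p\,f_p(0,\tau)$, and put
\[
 \Xi_j=\int_0^\tau f_1(p,\tau')\,d\tau'-\int_\tau^\infty(f-f_1)(p,\tau')\,d\tau' .
\]
Both integrals converge because $0<j/3<1$. The result is homogeneous, and it is smooth on $\mathbf H$: near $\tau=0$ this follows from \eqref{transport}, since $\Xi_j(p,0)$ is a multiple of $|p|^{1+j/3}$ on each half-line. It is the only such solution, because $|p|^{1+j/3}$ is not smooth at $p=0$. Now $e$ is $\eps^3$ times a function of polynomial growth, which proves (1).

For $\eps=0$, the coordinates $p$ and $s$ are orthogonal, and
\[
 |\nabla p|=r^2,\quad|\nabla s|=w_0^{-1},\quad|A|=-V=w_0^{-1}\sech s,\quad
 \partial_t^\perp=\partial_t-w_0^{-2}\tanh s\,\partial_s
\]
in the original variables. Smooth dependence on $\eps$ gives (3) and the estimates for $w_0V$, $|\nabla p|^2$, and $\nabla p\cdot\nabla s$. It also gives $V_p=\tO(\rho^{-5})$, and hence the estimate for $\nabla V\cdot\nabla p$. The bound on $V$ for large $|s|$ follows from (2). Finally, $p$ is a cubic polynomial on $\RR^3$, and $(\partial_t^\perp-\Delta)p$ equals $\Ee\,\partial_\nu p$ minus the tangential trace of its Hessian. This proves (4).

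If $\zeta=z_*+z_*^2(z'+ix')$, with $|z'|+|x'|=O(R)$, then
\[
 \Re Z=\tau/\sigma+z_*^4(z'\cos\alpha+x'\sin\alpha)+\tO(\rho^5).
\]
Comparing with \eqref{ansatz} gives the first assertion of (5), where $o$ is the value of $\Xi_1$ at the point of $\mathbf H$ for which $\zeta(\tau/\sigma+ip)=1$.

To first order in $\eps$, the parameter $\beta$ only translates the cylinder in the $y$-direction and multiplies its width by $1+\eps\Re(\beta\zeta)$; see \eqref{w-expansion}. The latter multiplies $\sech^2s$ in \eqref{frozen} by $(1+\eps\Re(\beta\zeta))^2$. So $\beta$ contributes $-2\Re(\beta\zeta)\sech^2s$ to $F_1$. Since $\int_\RR\sech^3=\pi/2$, it contributes $-\Re(\beta\zeta)/\sigma$ to the right side of \eqref{transport}. Since $\partial_\tau\zeta=e^{i\alpha}/(\sigma\zeta^2)$, its contribution to $\Xi_1$ is $-\frac14\Re(\beta e^{-i\alpha}\zeta^4)$. This completes the proof of (5).
\end{proof}

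The {\bf left edge} is the mirror image in $\{x=0\}$ of the right edge for the parameter $\overline\beta$. It joins the same two sheets $U^\pm$, and near the vertex it approximates $\Gamma^-(o_0-\frac14\Re(\beta e^{i\alpha}))$. Because $0<\alpha<\pi/2$, we have:

\begin{corollary}\label{beta-corollary}
Given $o^+$ and $o^-$, there is a unique $\beta$ for which the right and left edges approximate $\Gamma^+(o^+)$ and $\Gamma^-(o^-)$.
\end{corollary}

\section{The Approximate Flow}\label{approximate-section}

We now assemble closed surfaces $\Sigma_t$, for $-\tau_0\le t<0$. We first fix a small $r_1>0$, and then a much smaller $\tau_0$. All choices are made $\Gg$-equivariantly. Let $d\ge1$ be a smooth invariant function on $M$ that equals $-z$ outside a compact set. On the ends, $d$ is comparable to the distance from the origin.

{\bf Step 1: the ends.} For each end of $M$, take $o^\pm$ from Theorem~\ref{exponential-theorem} and $\beta$ from Corollary~\ref{beta-corollary}. The curves $\{s=0\}$ of the two edges project to curves in the $\zeta$-plane that cross transversely, within $O(z_*^2)$ of the point $z_*$. The outgoing halves (in $x>0$ for the right edge, and in $x<0$ for the left edge) bound a region of the disk $\{|\zeta|\le3r_1\}$ that contains $0$. Over that region we place the graphs of $U^+$ and $U^-$, and we join them by the right edge in $\{x\ge\ell\}$ and by the left edge in $\{x\le-\ell\}$.

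To be precise, write each edge as $U^\pm+u$, as in Lemma~\ref{edge-lemma}(2), and cut off $u$ between $|s|=R$ and $|s|=2R$. In the strip $|x|\le\ell$, interpolate between the two resulting functions with a cutoff in $x/\ell$. This defines a surface outside a ball of radius $O(z_*^2)$ about $z_*\ee_3$. In the strip, $|s|$ grows at least linearly with $|\zeta-z_*|/z_*^2$, because the edges tilt downward.

{\bf Step 2: the vertex.} Translate by $-z_*\ee_3$, dilate by $z_*^{-2}$, and use the time $\theta=1/z_*$. Note that $dz_*/dt=-z_*^{-2}$ and $d\theta/dt=z_*^{-4}$. By Theorem~\ref{exponential-theorem} and Lemma~\ref{edge-lemma}(5), the surfaces of Step~1 are normal graphs over the part of $M$ where $|\log\rho|\le d\le R$, with height $\tO(\rho)+O(e^{-\mu d})$ for some $\mu>0$. Multiply the height by a cutoff that is $0$ for $d\le|\log\rho|$ and $1$ for $d\ge2|\log\rho|$. Use $M$ itself for $d\le|\log\rho|$.

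{\bf Step 3: the caps.} Over $\{2r_1\le|\zeta|\le3r_1\}$, each end is now the lateral boundary of a thickened sector, and it is smooth up to $t=0$. Close it with a disk by rounding off the outer face of that thickened sector. We require only that the disk lie in $\{|\zeta|\ge2r_1\}$ and depend smoothly on $t\in[-\tau_0,0]$.

The result is a smooth family of immersed surfaces $\Sigma_t$ diffeomorphic to $\overline M$. Away from the origin, it is smooth up to $t=0$.

Fix a large constant $d_0$. The {\bf vertex region} is the part of $\Sigma_t$ where $d\le R$. The {\bf wing region} of a right edge is the part where $|s|\le R$, $x\ge-\ell$, and $d\ge d_0$, and similarly for a left edge. The {\bf sheet region} of $U^\pm$ is the part that lies along the graph of $U^\pm$, with the sets $|s|<1$ and $d<d_0$ removed. We set $d=\infty$ outside the vertex region, and $|s|=\infty$ outside the wing regions. We decrease $\mu$ so that $\mu\le1/4$ and so that $|s|\ge\mu d-C$ on the part of the vertex region where $|x|\le\ell$.

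\begin{proposition}\label{approximate-proposition}
The family $\Sigma_t$ has bounded geometry at scale $\ell$: $\ell A$ and $\ell V$ are $O(1)$. Where $\rho\le r_1$, it has the following properties.
\begin{enumerate}
\item The vertex region is a graph of size $O(\rho^\mu)$ over $z_*\ee_3+z_*^2M$. There $P$ differs from $z_*^{-4}(\partial_\theta-L)$ by an operator of size $O(\rho^\mu)$.
\item Each wing region is a graph of size $O(e^{-\mu d}+\rho^\infty)$ over its edge.
\item Each sheet region is a graph $y=U^\pm+u$, where $u/\ell=O(e^{-|s|}+e^{-\mu d}+\rho^\infty)$.
\item $\ell\Ee=\tO(\rho^3e^{-|s|})+O(\rho^{\mu/2}e^{-\mu d/4}+\rho^\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cutoffs at $|s|\approx R$ make changes of size $O(\rho^\infty)$. The interpolation in the strip makes changes of size $O(e^{-\mu d}+\rho^\infty)$. In Step~2, the height is $O(\rho^\mu)$, since $e^{-\mu d}\le\rho^\mu$ for $d\ge|\log\rho|$. For $d\le2|\log\rho|$, the term $\tO(\rho)$ is also $O(e^{-\mu d})$. This gives the descriptions as graphs.

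The family $z_*\ee_3+z_*^2M$ moves down with speed $z_*^{-2}$, which is the speed of the translator $z_*^2M$. The change of scale contributes only $O(\rho d)$ to $\ell\Ee$, and an operator of that size to $P$. This gives the rest of (1). It also shows that $\ell\Ee=O(\rho^\mu)$ for $d\le2|\log\rho|$. For larger $d$, we use Lemma~\ref{edge-lemma}(1) together with (2), and the fact that the sheets are exact solutions. In both ranges we obtain (4).
\end{proof}

\section{Three Model Problems}\label{model-section}

In this section, we solve the linearized equation separately at the vertex, on a sheet, and on an edge. Every solution that we construct depends linearly on the right side.

Fix $q=100$. About each spacetime point, take the cylinder $C$ of spatial radius $c\ell$ and time radius $c^2\ell^2$, intersected with $\{t<0\}$. Here $c$ is a small constant, and the cylinder follows the normal trajectories. Define functions of the center point by
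\begin{gather*}
 [f]_0=\Big(\ell^{-4}\int_C|f|^q\Big)^{1/q},\\
 [v]_2=[v]_0+\ell[\nabla v]_0+\ell^2[\nabla^2v]_0+\ell^2[\partial_t^\perp v]_0 .
\end{gather*}
By the Sobolev inequality, $|v|+\ell|\nabla v|\lesssim[v]_2$.

\subsection*{The vertex}
This is the only place where nondegeneracy is used.

\begin{lemma}\label{vertex-lemma}
Let $0<\delta'<1/2$ and $\gamma>0$, and let $\theta_0$ be large. If $f$ is an invariant function on $M\times[\theta_0,\infty)$ with $|f|\le\theta^{-\gamma}e^{-\delta'd}$, then there is a solution of $(\partial_\theta-L)v=f$ with $|v|\lesssim\theta^{-\gamma}e^{-\delta'd}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{barrier-lemma}, there are a positive function $W$ on $M$ comparable to $e^{-\delta'd}$, and a compactly supported invariant function $\chi\ge0$, such that $(L-\chi)W\le-cW$ everywhere. Solve
\[
 (\partial_\theta-L+\chi)v_1=f,\qquad v_1(\cdot,\theta_0)=0 .
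\]
If $\theta_0$ is large, a multiple of $\theta^{-\gamma}W$ is a barrier. Thus $|v_1|\lesssim\theta^{-\gamma}e^{-\delta'd}$. Extend $v_1$ by zero to $\theta<\theta_0$.

The operator $L$ is self-adjoint on $L^2(M,e^{-z})$ and bounded above. The positive supersolution $W$ shows that $L-\chi\le-c$. Since $\chi$ is a relatively compact perturbation, the essential spectrum of $L$ lies in $(-\infty,-c]$. By nondegeneracy, $0$ is not in the spectrum of $L$ on invariant functions. Let $\Pi_+$ and $\Pi_-$ be the positive and negative spectral projections, and put
\[
 v_2(\theta)=\int_{-\infty}^\theta e^{(\theta-\theta')L}\Pi_-(\chi v_1)\,d\theta'
 -\int_\theta^\infty e^{(\theta-\theta')L}\Pi_+(\chi v_1)\,d\theta' .
\]
Then $(\partial_\theta-L)v_2=\chi v_1$. Both kernels decay exponentially in $|\theta-\theta'|$, so the $L^2(e^{-z})$ norm of $v_2(\theta)$ is $\lesssim\theta^{-\gamma}$. Local estimates give $|v_2|\lesssim\theta^{-\gamma}e^{-d/2}$. Take $v=v_1+v_2$.
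\end{proof}

\subsection*{A sheet}

\begin{lemma}\label{heat-lemma}
Let $f$ be a function on $\RR^2\times(-\infty,0)$, supported in $\{\rho\le1\}$, with $|f|\le\rho^{7/2}$. There is a solution of $(\partial_t-\Delta)h=f$ with $|h|\lesssim\rho^{11/2}$.
\end{lemma}

\begin{proof}
For dyadic $\lambda\le1$, let $h_\lambda$ be the forward solution whose right side is $f$ restricted to $\{\lambda<\rho\le2\lambda\}$. Then $|h_\lambda|\lesssim\lambda^{11/2}$, and $h_\lambda$ is caloric in $\{\rho<\lambda\}$. Let $T_\lambda$ be its Taylor polynomial at the origin of parabolic degree $5$, which is also caloric. Then
\[
 |h_\lambda-T_\lambda|\lesssim\lambda^{11/2}\min\{(\rho/\lambda)^5,(\rho/\lambda)^6\}.
\]
Take $h=\sum_\lambda(h_\lambda-T_\lambda)$.
\end{proof}

\subsection*{An edge}
An edge can be displaced at very little cost, and such displacements diffuse slowly along it. They are governed by the operator $\partial_t-r^4\partial_p^2$ on $\mathbf H$. The natural distance for that operator is
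\[
 \Lambda=(\tau^{7/3}+p^2)^{3/7},\qquad\text{which satisfies}\qquad r^3\lesssim\Lambda\lesssim r^{18/7}\quad(r\le1).
\]
Fix $\kappa$ with $35/18<\kappa<2$, and put $G=\Lambda^\kappa/r^3$. By the choice of $\kappa$, there is an $\eta>0$ such that
\begin{equation}\label{G-bounds}
 r^{3-\eta}\lesssim G\lesssim r^{2+\eta}\qquad(r\le1).
\end{equation}

\begin{lemma}\label{slow-lemma}
Let $g$ be a function on $\mathbf H$, supported in $\{r\le1\}$, with $|g|\le G$. There is a solution of $\psi_t-r^4\psi_{pp}=g$ on $\{\tau>0\}$ such that $|\psi|\lesssim\Lambda^\kappa(1+|\log r|)$ for $r\le1$.
\end{lemma}

\begin{proof}
Write $a=r^4$. It is homogeneous of degree $4/3$ and comparable to $(\tau+|p|)^{4/3}$. For dyadic $\lambda\lesssim1$, let $\psi_\lambda$ be the bounded forward solution whose right side is $g$ restricted to $\{\lambda<\tau\le2\lambda\}$. It vanishes for $\tau\ge2\lambda$. The right side is $\lesssim m_\lambda/\lambda$, where
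\[
 m_\lambda(p)=\lambda\,(\lambda^{7/3}+p^2)^{3\kappa/7}(\lambda^2+p^2)^{-1/2}.
\]
The $j$th derivative of $m_\lambda$ is $\lesssim m_\lambda(\lambda^{7/6}+|p|)^{-j}$. It follows that
\begin{equation}\label{m-bounds}
 a|m_\lambda''|+|a_pm_\lambda'|\lesssim m_\lambda/\lambda\qquad(\tau\le2\lambda).
\end{equation}
Thus a multiple of $e^{C(2\lambda-\tau)/\lambda}m_\lambda$ is a barrier, and $|\psi_\lambda|\lesssim m_\lambda$. (The maximum principle applies because $a\lesssim1+p^2$.)

At the time $\tau=\lambda/2$, interior estimates on the length scale $(a\lambda)^{1/2}\gtrsim\lambda^{7/6}$ give
\begin{equation}\label{pp-bound}
 |\partial_p^2\psi_\lambda|\lesssim\lambda^{-7/3}m_\lambda .
\end{equation}
After that time, $u=\partial_p^2\psi_\lambda$ solves $u_t=au_{pp}+2a_pu_p+a_{pp}u$. Since $|a_{pp}|\lesssim\tau^{-2/3}$ is integrable in time, \eqref{m-bounds} and the maximum principle show that \eqref{pp-bound} holds for all $\tau\le\lambda/2$.

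Where $\Lambda\le\lambda/4$, we have $m_\lambda\lesssim\lambda^\kappa$, and so
\[
 |\partial_p^2\psi_\lambda|\lesssim\lambda^{\kappa-7/3},\qquad
 |\partial_t\psi_\lambda|\lesssim\Lambda^{4/3}\lambda^{\kappa-7/3}.
\]
Hence $\psi_\lambda$ has a $C^{1,1}$ limit at $\tau=0$ near $p=0$. Let $T_\lambda(p)$ be the affine function tangent to that limit at $p=0$. It solves the homogeneous equation, and
\begin{gather*}
 |\psi_\lambda-T_\lambda|\lesssim\lambda^{\kappa-7/3}\Lambda^{7/3}\quad\text{if }\Lambda\le\lambda/4,\\
 |T_\lambda|\lesssim\lambda^\kappa(1+|p|\lambda^{-7/6})\quad\text{everywhere.}
\end{gather*}

Take $\psi=\sum_\lambda(\psi_\lambda-T_\lambda)$. The terms with $\lambda\ge4\Lambda$ contribute $\lesssim\Lambda^\kappa$, because $\kappa<7/3$. The remaining $T_\lambda$ contribute $\lesssim\Lambda^\kappa$, because $\kappa>7/6$. The remaining $\psi_\lambda$ contribute at most a constant times
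\[
 \Lambda^\kappa\sum_{\tau/2\le\lambda\le4\Lambda}\frac{\lambda}{\lambda+|p|}\lesssim\Lambda^\kappa(1+|\log r|).\qedhere
\]
\end{proof}

From now on, $\delta=1/50$.

\begin{proposition}\label{edge-proposition}
Let $f$ be a function on the edge $S$, supported where $r\le2r_1$ and $|s|\le R$, with $\ell|f|\le Ge^{-\delta|s|}$. There is a function $v$ such that, for $r\le2r_1$ and $|s|\le R$,
\begin{align}
 \ell^{-1}[v]_2&\lesssim\rho^{-1}|\log\rho|\,Ge^{-\delta|s|},\label{edge-size}\\
 \ell\,[Pv-f]_0&\lesssim\rho^{1/4}Ge^{-\delta|s|}.\label{edge-remainder}
\end{align}
\end{proposition}

\begin{proof}
Extend $f$ by zero to all $s\in\RR$, and write
\[
 f=\frac{g\sech s}{w_0}+f_\perp,\qquad g(p,\tau)=\frac{w_0}\pi\int_\RR f\,ds .
\]
Then $|g|\lesssim G$ and $\int_\RR f_\perp\,ds=0$. We treat the two terms separately.

Let $F=\int_{-\infty}^sf_\perp$, so that $|F|\lesssim r^{-2}Ge^{-\delta|s|}$. Solve
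\[
 \Phi_t-r^4\Phi_{pp}-w_0^{-2}(\Phi_{ss}+\Phi_s\tanh s)=F
\]
forward in time on $\{r<4r_1\}\times\RR$, with zero initial and boundary values. We have
\[
 (\partial_s^2+\tanh s\,\partial_s)\cosh^{-\delta}s\le-\delta(1-\delta)\cosh^{-\delta}s .
\]
Also, $\partial_t$ and $r^4\partial_p^2$ multiply $r^2G$ by factors that are $\lesssim r^{-3}$, which is small compared with $w_0^{-2}$. Thus a multiple of $r^2G\cosh^{-\delta}s$ is a barrier for $\Phi$. The function $v_\perp=\Phi_s$ solves $P_0v_\perp=f_\perp$. Interior estimates, applied first to $\Phi$ and then to $v_\perp$, give $[v_\perp]_2\lesssim\ell Ge^{-\delta|s|}$. By Lemma~\ref{edge-lemma}(3), $\ell[Pv_\perp-f_\perp]_0$ satisfies the bound in \eqref{edge-remainder}.

Next let $\psi$ be given by Lemma~\ref{slow-lemma}. Consider a rectangle in $\mathbf H$ of width $r^{7/2}$ in $p$ and length $r^3$ in time. On it, $r$ and $G$ vary by bounded factors, and after rescaling the equation is uniformly parabolic. Interior estimates therefore give
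\begin{equation}\label{psi-bounds}
\begin{gathered}
 |\psi|\lesssim r^3|\log r|\,G,\qquad|\psi_p|\lesssim r^{-1/2}|\log r|\,G,\\
 [\psi_t]_0+r^4[\psi_{pp}]_0\lesssim r^{-3/(2q)}|\log r|\,G .
\end{gathered}
\end{equation}
(The factor $r^{-3/(2q)}$ appears because the cylinders that define $[\,\cdot\,]_0$ have width $r^4$ in $p$ and length $r^4$ in time.)

Let $J$ be $-V$ times a cutoff in $s/|\log r|$ that is $1$ for $|s|\le3|\log r|$ and $0$ for $|s|\ge6|\log r|$. By Lemma~\ref{edge-lemma}(4),
\[
 w_0J=\sech s+\tO(\rho),\qquad\nabla J\cdot\nabla p=\tO(\rho^{-1}).
\]
By \eqref{PV} and Lemma~\ref{edge-lemma}(1), $PV=\tO(\rho^{-3})$. Since $V=O(1)$ where the cutoff varies, $PJ=O(\rho^{-4})$. Now
\[
 P(J\psi)=J\big(\psi_t-|\nabla p|^2\psi_{pp}\big)+\psi\,PJ
 +\psi_p\big(J(\partial_t^\perp-\Delta)p-2\nabla J\cdot\nabla p\big).
\]
We use \eqref{psi-bounds} and Lemma~\ref{edge-lemma}(4), and we ignore powers of $|\log\rho|$. After multiplication by $\ell$, the first term differs from $\ell g\sech s/w_0$ by at most $\rho^{1-3/(2q)}G$, the second is at most $\rho G$, and the third is at most $\rho^{1/2}G$. On the support of $J$ we have $e^{\delta|s|}\lesssim\rho^{-6\delta}$, and off that support $\sech s\lesssim\rho e^{-\delta|s|}$. Since $1/2-6\delta>1/4$, the function $v=J\psi+v_\perp$ satisfies \eqref{edge-remainder}. The bound \eqref{edge-size} follows from \eqref{psi-bounds}, because $\ell J=O(e^{-\delta|s|})$.
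\end{proof}

\section{The Linearized Flow}

We now combine the three model problems on $\Sigma$. Put $\delta'=\mu\delta$, and define the weight
\begin{equation}\label{weight}
 \omega=\rho^{11/2}+Ge^{-\delta|s|}+\rho^{\mu/4}e^{-\delta'd}.
\end{equation}
The middle term is present in each right wing region for $x\ge0$, and in each left wing region for $x\le0$. Wherever one of the last two terms is switched off, it is dominated by the others. (Along $x=0$, this is because $\delta|s|\ge\delta'd-C$.) Thus $\omega$ varies by a bounded factor on each cylinder. On the caps we take $\omega=1$. We work on the time interval $[-\tau_0/2,0)$, with the norm
\[
 \|f\|=\sup\,\ell\,[f]_0/\omega .
\]
For $0<T<\tau_0/2$, let $\mathbf 1_T$ be the characteristic function of $\{t>-T\}$.

We will use the following observation twice. Suppose that $f$ is bounded and supported in $\{\rho\ge r_0\}$ for some $r_0>0$. Then
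\begin{equation}\label{short-time}
 \|\mathbf 1_Tf\|\le C(r_0)\,T^{1/q}\sup|f| .
\end{equation}

\begin{theorem}\label{linear-theorem}
There is a linear operator $\Tt$ on invariant functions such that
\[
 [\Tt f]_2\lesssim\ell\,\omega^{1/2}\|f\|,
\]
and such that, for all sufficiently small $T$,
\[
 \|\mathbf 1_T(P\Tt f-f)\|\le\tfrac12\|f\| .
\]
\end{theorem}

\begin{proof}
We may assume that $\|f\|=1$. It is enough to construct $\Tt f$ without regard to its invariance, since we can average over $\Gg$ at the end.

First we reduce to right sides that are pointwise bounded. Decompose $f$ by a partition of unity at scale $\ell$. Solve $Pv=f$ for each piece on a slightly larger cylinder, with zero initial and boundary values. Multiply each solution by a cutoff that equals $1$ on the support of its piece, add the results, and average over $\Gg$. The commutators of $P$ with the cutoffs have order at most one. By the $L^q$ estimates and the Sobolev inequality, the resulting function $\Tt_0f$ satisfies
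\[
 [\Tt_0f]_2\lesssim\ell\omega,\qquad\ell|f'|\lesssim\omega,\qquad\text{where }f'=f-P\Tt_0f .
\]

\begin{claim*}
There are an $\eta>0$ and a function $v$, depending linearly on $f'$, such that
\[
 [v]_2\lesssim\ell\omega^{1/2}\quad\text{and}\quad\ell[Pv-f']_0\lesssim\rho^\eta\omega\qquad\text{where }\rho\le r_1/2 .
\]
\end{claim*}

To prove the claim, divide $\{\rho\le r_1\}$ invariantly into three parts, according to which term of \eqref{weight} is largest, and split $f'$ accordingly. We call the three kinds of pieces $f_1$, $f_2$, and $f_3$. On the support of $f_1$, we have $|s|,d\gtrsim|\log\rho|$. On the support of $f_2$, we have $|s|\lesssim|\log\rho|\lesssim d$. On the support of $f_3$, we have $d\lesssim|\log\rho|$. Thus each cutoff used below equals $1$ on the support of the corresponding piece. We transfer functions between $\Sigma$ and the models by means of the graphs in Proposition~\ref{approximate-proposition}.

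{\bf Case 1: a sheet.} Regard $f_1$ as a function of $(\zeta,t)$, extended by zero. Then $|f_1|\lesssim\rho^{7/2}$. Let $h$ be given by Lemma~\ref{heat-lemma}. Interior estimates at scale $\rho$ give
\[
 |\nabla h|\lesssim\rho^{9/2},\qquad[\nabla^2h]_0+[h_t]_0\lesssim\rho^{7/2-4/q}.
\]
In particular, $\ell^{-1}[h]_2\lesssim\rho^{7/2}\le\omega^{1/2}$. Let $v_1$ be $h$ times a cutoff that is supported in the sheet region and equals $1$ where $|s|\ge2$ and $d\ge2d_0$.

On the graph of $U^\pm$, the operator $P$ differs from $\partial_t-\Delta_{\RR^2}$ by terms of orders $2$, $1$, $0$ whose coefficients are bounded by multiples of $\rho^2$, $\rho$, $1$. By Proposition~\ref{approximate-proposition}(3), passing to $\Sigma$ and inserting the cutoff adds an operator of size $O(e^{-|s|}+e^{-\mu d}+\rho^\infty)$. Hence
\[
 \ell[Pv_1-f_1]_0\lesssim\rho^{15/2-4/q}+\rho^{7/2}(e^{-|s|}+e^{-\mu d}).
\]
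By \eqref{G-bounds}, this is $\lesssim\rho^{1/2}\omega$.

{\bf Case 2: an edge.} Say that it is a right edge. Apply Proposition~\ref{edge-proposition} to $f_2$. Let $v_2$ be the solution times a cutoff that is supported in the wing region and equals $1$ where $x\ge0$, $d\ge2d_0$, and $|s|\le R/2$. By \eqref{G-bounds}, the right side of \eqref{edge-size} is $\lesssim G^{1/2}e^{-\delta|s|}$ and is also $\lesssim\rho e^{-\delta|s|}$. The first bound applies for $x\ge0$. For $-\ell\le x\le0$, the second bound is $\lesssim\rho e^{-\delta'd}+\rho^\infty$. Thus $[v_2]_2\lesssim\ell\omega^{1/2}$.

Besides \eqref{edge-remainder}, there are remainders from the cutoff and from the difference between $\Sigma$ and the edge. By the second bound and Proposition~\ref{approximate-proposition}(2), they contribute $\lesssim\rho e^{-\delta'd}+\rho^\infty$. Thus $\ell[Pv_2-f_2]_0\lesssim\rho^{1/4}\omega$.

{\bf Case 3: the vertex.} In the vertex region, $\rho$ is comparable to $z_*=1/\theta$. Apply Lemma~\ref{vertex-lemma}, with $\gamma=\mu/4$, to the invariant function $z_*^2f_3$. Multiply the solution by $z_*^2$ and cut it off between $d=R/2$ and $d=R$, to get $v_3$. Interior estimates give $[v_3]_2\lesssim\ell\omega$. The cutoff contributes $O(\rho^\infty)$ to the remainder. By Proposition~\ref{approximate-proposition}(1), $\ell[Pv_3-f_3]_0\lesssim\rho^\mu\omega$.

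Adding these functions over the finitely many sheets and edges and the vertex proves the claim.

Let $r_0<r_1/4$. Let $\chi$ be a function of $\rho$ that is $1$ for $\rho\le r_0$ and $0$ for $\rho\ge2r_0$, and put $\Tt f=\Tt_0f+\chi v$. Then
\[
 P\Tt f-f=\chi(Pv-f')+[P,\chi]v-(1-\chi)f' .
\]
By the claim, the first term has norm $\lesssim r_0^\eta$. We fix $r_0$ so that this norm is at most $1/4$. The other two terms are bounded and are supported in $\{\rho\ge r_0\}$. By \eqref{short-time}, their restrictions to $\{t>-T\}$ have norm at most $1/4$ when $T$ is small.
\end{proof}

\section{The Exact Flow}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
The normal graph of a small function $v$ over $\Sigma_t$ moves by mean curvature if and only if
\begin{equation}\label{graph-equation}
 \Ee+Pv+Q(v)=0 .
\end{equation}
Here $Q$ is smooth in $v$ and $\nabla v$, is affine in $\nabla^2v$, and vanishes to second order at $v=0$. Since $\Sigma$ has bounded geometry at scale $\ell$,
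\[
 [Q(v)-Q(\tilde v)]_0\lesssim\ell^{-3}\big([v]_2+[\tilde v]_2\big)[v-\tilde v]_2
\]
whenever $[v]_2/\ell$ and $[\tilde v]_2/\ell$ are small. By Theorem~\ref{linear-theorem}, it follows that
\begin{equation}\label{quadratic}
 \|Q(\Tt f)-Q(\Tt\tilde f)\|\lesssim(\|f\|+\|\tilde f\|)\,\|f-\tilde f\|
\end{equation}
for small $f$ and $\tilde f$. The constant does not depend on $T$.

By Proposition~\ref{approximate-proposition}(4) and \eqref{G-bounds}, $\ell|\Ee|\lesssim\rho^\eta\omega$ for some $\eta>0$. Splitting $\Ee$ at $\rho=r_0$, using \eqref{short-time}, and letting first $T$ and then $r_0$ tend to $0$, we see that
\begin{equation}\label{small-error}
 \lim_{T\to0}\|\mathbf 1_T\Ee\|=0 .
\end{equation}

On invariant functions supported in $\{t\ge-T\}$, consider the map
\[
 f\mapsto\mathbf 1_T\big(f-P\Tt f-\Ee-Q(\Tt f)\big).
\]
By Theorem~\ref{linear-theorem} and \eqref{quadratic}, it has Lipschitz constant at most $3/4$ on a small ball whose radius is independent of $T$. By \eqref{small-error}, it maps that ball into itself when $T$ is small. Let $f$ be the fixed point. Then $v=\Tt f$ solves \eqref{graph-equation} for $-T<t<0$, and
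\begin{equation}\label{final-bound}
 [v]_2\lesssim\ell\omega^{1/2}.
\end{equation}
The functions $v$ and $\nabla v$ are H\"older continuous, so Schauder theory shows that $v$ is smooth. Let $N_t$ be the graph of $v$ over $\Sigma_t$, and replace $T$ by $T/2$. After reparametrization, $N_t$ is a smooth mean curvature flow of immersions of $\overline M$. Away from the origin it is smooth up to $t=0$. This is Assertion~(1).

Since $\omega\to0$ as $\rho\to0$, \eqref{final-bound} and the Schauder estimates show that $v/\ell$ and all its fast derivatives tend to $0$ as $\rho\to0$. Thus Assertion~(2) follows from Proposition~\ref{approximate-proposition}(1). (No other part of $\Sigma_t$ comes within a bounded multiple of $z_*^2$ of the vertex.) Since $M$ is not flat, this also gives the lower bound in Assertion~(3).

Every edge stays at distance $\gtrsim z_*$ from the origin. Thus, for a small $c>0$, the part of $\Sigma_t$ with $\rho\le cz_*$ consists of the $2k$ graphs $y=U^\pm$. There $\Ee=0$ and $\omega=\rho^{11/2}$, so $|v|\lesssim\rho^{19/4}$ and $|\nabla^2v|\lesssim\rho^{3/4}$. Hence the curvature of $N_t$ is bounded on that part. On the rest of $N_t$, we have $|A|\lesssim\ell^{-1}\lesssim z_*^{-2}$. This proves Assertion~(3).

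Finally, $|t|^{1/2}/z_*\to0$ and $|U^\pm|\lesssim\rho^2$. Hence the parabolic dilations of $N_t$ about the origin converge to $2k$ copies of the plane $\{y=0\}$, which is Assertion~(4).
\end{proof}

\appendix
\section{Notation}

The following symbols are used in more than one section.

\begin{itemize}
\item[] $b^\pm$, $\sigma$, $\alpha$, $\Gamma^\pm(o)$: data of a $\Delta$-end. \S\ref{ends-section}.
\item[] $d$: depth in the vertex region. \S\ref{approximate-section}.
\item[] $\Ee$, $P$: error and linearized operator. \S\ref{edges-section}.
\item[] $[f]_0$, $[v]_2$, $G$, $\Lambda$: local norms and edge weights. \S\ref{model-section}.
\item[] $\ell$, $\rho$, $R$, $\tau$, $\zeta$: scales and coordinates near the origin. \S\ref{edges-section}.
\item[] $\omega$: the weight \eqref{weight}.
\item[] $p$, $s$, $r$, $w_0$: coordinates and scales on an edge. \S\ref{edges-section}.
\item[] $z_*$, $\theta$: height of the vertex and rescaled time. \S\ref{approximate-section}.
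\end{itemize}

\end{document}
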